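# Online Dimension Reduction against Adaptive Adversaries via Interlacing Projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random projection reduces the dimension of a stream of points only if the stream does not depend on the projection. We study the case where each point must be embedded irrevocably on arrival, and may be chosen after all earlier images have been seen. There are two difficulties. Every fixed continuous map is eventually attacked, so the map must keep changing without contradicting its earlier outputs. Moreover, treating the distance scales separately loses a factor $\sqrt{\log\Phi}$ on inputs of aspect ratio $\Phi$. We overcome the first difficulty with stable time labels, and the second with an interlacing inequality along the regularization path of the constrained LASSO. The result is a deterministic online embedding of any $n$ Euclidean points into $(\log n\Phi)^{O(1)}$ dimensions with distortion $2^{O((\log^* n\Phi)^2)}$. For polynomial aspect ratio, the dimension is polylogarithmic and the distortion grows more slowly than every iterated logarithm of $n$.

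**Keywords** Johnson–Lindenstrauss Lemma · Online Embedding · Adaptive Adversary · Regularization Path · Lipschitz Extension

## 1 Introduction

The Johnson–Lindenstrauss (JL) lemma maps any $n$ Euclidean points into $O(\log n)$ dimensions with small distortion (Johnson and Lindenstrauss 1984). It is a routine first step in clustering, similarity search and numerical linear algebra. It also suits data that arrive over time, because the random matrix can be drawn before any point is seen.

This last advantage disappears when later points depend on earlier outputs. Suppose that a linear map into $\mathbb R^N$ is used. An adversary submits $N+1$ orthonormal vectors, reads their images, and computes a unit vector in the kernel. It then submits this vector and its negative, which receive the same image. A fixed continuous nonlinear map also identifies two antipodal unit vectors, by the Borsuk–Ulam theorem. So we are led to ask *whether polylogarithmic dimension is possible at all when the input is adaptive and the outputs are final*.

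In this paper we show that it is, with almost constant distortion. We choose a new linear map at every time step, and encode each point by a mixture of a few of these maps. This handles a short range of distances. To handle a long range, we process the scales from coarse to fine. Each stage outputs a low-dimensional code and passes on a high-dimensional residual. We arrange that the squared length lost by the residual controls, and is controlled by, the squared length recorded in the code. The contributions of the stages then telescope.

Our main contributions are the following.

- **(A)** A deterministic online embedding of Euclidean distances with polylogarithmic dimension and almost constant distortion. To our knowledge, no earlier algorithm attains polylogarithmic dimension and sublogarithmic distortion in this model.
- **(B)** A widening theorem, which multiplies the number of scales handled by an online embedding by $m$, at a cost in distortion independent of $m$.
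- **(C)** Two ways to split a point into a code and a residual, one by interlacing convex projections and one by Gaussian smoothing.
- **(D)** An online procedure that turns a map that is Lipschitz up to an additive error into a nearby Lipschitz map.

We do not reach distortion $1+\varepsilon$, the dimension depends on $\log\Phi$, and we make no claim about running time.

Section 2 reviews related work. Section 3 states the problem and develops the algorithm, and Section 4 gives its guarantees. Section 5 concludes. All proofs are in the Supplementary Material.

## 2 Related work

### 2.1 Online Metric Embeddings

Indyk et al. (2010) gave randomized online embeddings of general metrics against an oblivious adversary. Newman and Rabinovich (2020) studied deterministic embeddings against an adaptive adversary, which is our model. They treated the line and spaces of exponential dimension, and left the dimensions in between open. Bhore et al. (2024) embedded general metrics into $\ell_2$ deterministically with distortion $O(\log n\sqrt{\log\Phi})$.

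A Euclidean input embeds online into $\ell_2^n$ isometrically. The question here is therefore the dimension of the target.

### 2.2 Dimension Reduction under Adaptive Inputs

The JL lemma can be derandomized when all points are known in advance (Engebretsen et al. 2002). Hardt and Woodruff (2013) showed that linear sketches cannot estimate Euclidean norms under adaptive queries. Bogdanov et al. (2025) studied the computational robustness of a public random matrix on grid inputs. Robustness has also been obtained for particular tasks, including streaming statistics (Ben-Eliezer et al. 2020), distance queries (Cherapanamjeri and Nelson 2020) and clustering (Guo et al. 2026).

The closest results are terminal embeddings and outer extensions (Elkin et al. 2017; Mahabadi et al. 2018; Narayanan and Nelson 2019). A terminal embedding preserves the distances from a new point to a fixed set, but not the distances among new points. An outer extension preserves both, but adds coordinates and multiplies the distortion each time it is applied. We need $n$ successive extensions inside one low-dimensional space.

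### 2.3 Multiscale Constructions and Stable Selection

Interleaving widely separated scales goes back to Assouad (1983). The feature map of Schoenberg (1938) was used to isolate a scale by Bartal et al. (2011) and by Gottlieb and Krauthgamer (2015). Supplying a missing part of a metric by small oscillations is the method of Nash (1954). Our Lemma 1 adapts the $\log^*$ recursion for private and replicable interior points (Beimel et al. 2013; Bun et al. 2015; Impagliazzo et al. 2022).

Assouad-type constructions sum the scales by replacing each distance $d$ with $d^\alpha$ for some $\alpha<1$. The splitting in Section 3.3 lets us keep the distances themselves.

## 3 Online Dimension Reduction

In this section we state the problem, construct an embedding for a short range of distances, and describe the cascade that widens the range.

### 3.1 Problem Definition

An *online map* receives points $x_1,\dots,x_n$ of a real Hilbert space, and its $t$-th output is a function of $x_1,\dots,x_t$. A deterministic online map that works for every stream also works against an adaptive adversary.

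**Problem 1.** Suppose that all pairwise distances lie in $[1,\Phi]$, where $n$ and $\Phi$ are known. Is there a deterministic online map of small distortion into dimension $(\log n\Phi)^{O(1)}$?

Throughout, $n\ge4$, logarithms are to base 2, and $\log^*$ counts the logarithms needed to reach a value at most 1. The letters $c,C$ and the symbol $\lesssim$ refer to positive absolute constants. For a pair of points, $d$ denotes their distance and $\Delta F$ the difference of their values under $F$. By Gram–Schmidt, any stream can be placed online in $\mathbb R^n$ with all inner products preserved.

**Definition 1.** For $D\ge1$, an *$(L,D,N)$-embedder* is a deterministic online map $F$ into $\mathbb R^N$ such that, on every stream of $n$ points, $|\Delta F|\le Dd$ for all pairs, and $|\Delta F|\ge d$ for all pairs with $2^{-L}\le d\le1$.

We use four standard facts.

- **(F1)** For vectors $z_1,\dots,z_M$ in the unit ball and $0<\eta<1$, some linear map $G$ into dimension $O(\eta^{-2}\log 2M)$ preserves every $\langle z_i,z_j\rangle$ up to $\eta$ (the JL lemma). Hence $\big||Gv|^2-|v|^2\big|\le\eta\lambda^2$ for all $v\in\lambda\,\mathrm{conv}\{\pm z_i\}$.
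- **(F2)** A Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant (Kirszbraun 1934).
- **(F3)** The nearest-point projection $P$ onto a closed convex set satisfies $\langle z-Pz,v-Pz\rangle\le0$ for all $v$ in the set. Hence $|\Delta P|^2\le\langle\Delta z,\Delta P\rangle$.
- **(F4)** For $r>0$ there is a Hilbert-valued map $\varphi_r$ with $\langle\varphi_r(x),\varphi_r(x')\rangle=\frac{r^2}{2}e^{-d^2/r^2}$ (Schoenberg 1938). It satisfies

$$|\varphi_r|\le r,\qquad d^2-\frac{d^4}{2r^2}\le|\Delta\varphi_r|^2\le d^2.\tag{1}$$

There is also a map $\chi_r:\mathbb R^N\to\mathbb R^{O(N^2)}$ satisfying (1). Take a 4-wise independent family $S$ of $O(N^2)$ sign vectors (Alon et al. 1986), and set
$$\chi_r(x)=r|S|^{-1/2}\big(\cos(\langle v,x\rangle/r),\ \sin(\langle v,x\rangle/r)\big)_{v\in S}.$$
Then (1) follows from $u^2-u^4/12\le2-2\cos u\le u^2$ and $\mathbb E\langle v,h\rangle^4\le3|h|^4$.

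### 3.2 Stable Labels

A linear map chosen at time $a$ is reliable on the convex hull of the first $a$ points. We therefore label each point by a few times at which it was already close to the stream. Nearby points must get similar labels, however far apart they arrive.

Let $\mathcal M_n$ be the set of nondecreasing $f:\{0,\dots,n\}\to[0,1]$ with $f(0)=0$ and $f(n)=1$. Call $a\in[n]$ *active* for $f$ if $f(a)>0$ and $f(a-1)<1$.

**Lemma 1 (Stable selection).** *There are an integer $2\le W=2^{O(\log^*n)}$ and a map $\xi$ from $\mathcal M_n$ to the nonnegative unit vectors of $\mathbb R^n$ such that $\xi(f)$ is supported on at most $W$ indices, all active for $f$, and $|\xi(f)-\xi(g)|\le W\|f-g\|_\infty$.*

By (F1), fix $e_1,\dots,e_n$ in dimension $O(W^2\log n)$ whose Gram matrix is entrywise within $1/(4W)$ of the identity. Whenever at most $2W$ of the vectors $v_a$ are nonzero,

$$\tfrac12\sum_a|v_a|^2\le\Big|\sum_ae_a\otimes v_a\Big|^2\le\tfrac32\sum_a|v_a|^2.\tag{2}$$

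Now let $y_1,\dots,y_n$ be a stream in the unit ball of $\mathbb R^n$, and fix a resolution $\tau\le1/6$. The map $\psi=\sqrt2\,\varphi_\tau/\tau$ takes unit values and satisfies $|\Delta\psi|\le\sqrt2\,d/\tau$. Put $c_0=0$ and
$$c_a(y)=\max_{u\le a}\langle\psi(y),\psi(y_u)\rangle,\qquad\Omega_b=\{y:\ |y|\le1,\ c_b(y)\ge\tfrac12\}.$$
Let $\Pi_a$ be the projection onto $\mathrm{conv}\{y_1,\dots,y_a\}$, and write $\mathrm{clip}(u)=\min(1,\max(0,u))$. We use two kinds of labels.

- *Early labels.* For $y\in\Omega_b$, let $\xi(y)$ be $\xi$ applied to $a\mapsto\mathrm{clip}(4c_a(y)-1)$. This vector is determined by $y$ and $y_1,\dots,y_b$. Each $a$ in its support has $a\le b$ and $c_a(y)>1/4$, so $|y-\Pi_ay|\le2\tau$.
- *Late labels.* For $y=y_t$, let $\xi^+(y)$ be $\xi$ applied to $b\mapsto\mathrm{clip}(4c_b(y)-3)$. This vector is known at time $t$. Each $b$ in its support has $b\le t$ and $c_b(y)>3/4$. So $\Omega_b$ contains every point of the unit ball within $\tau/6$ of $y$.

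Lemma 1 gives

$$|\Delta\xi|\le6Wd/\tau,\qquad|\Delta\xi^+|\le6Wd/\tau.\tag{3}$$

Our constructions are Lipschitz only up to an additive error. The next lemma removes that error without letting it accumulate over time.

**Lemma 2 (Online repair).** *Suppose that pairs $(x_t,v_t)$ with $v_t\in\mathbb R^N$ arrive online and satisfy $|\Delta v|\le|\Delta x|+\gamma$. Then one can output $v'_t\in\mathbb R^N$ online with $|\Delta v'|\le3|\Delta x|$ and $|v'_t-v_t|\le\sqrt2\,\gamma$.*

**Lemma 3 (Short range).** *For every $L\ge1$ there is an $(L,\ CW2^L,\ (W2^L\log n)^{O(1)})$-embedder.*

### 3.3 Splitting along a Regularization Path

For $y\in\Omega_b$ define the coarse approximation
$$p(y)=\sum_a\xi_a(y)^2\,\Pi_ay.$$
It satisfies $|p(y)-y|\le2\tau$, and its values on $\Omega_b$ are fixed from time $b$ on. Define also
$$\tilde y=\tfrac1{\sqrt2}\big(y,\varphi_\tau(y)\big),\qquad K_b=\mathrm{conv}\{\pm(y_u,0),\ \pm(0,\psi(y_u)):u\le b\}.$$
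Then $|\tilde y|\le1$ and $d^2(1-d^2/4\tau^2)\le|\Delta\tilde y|^2\le d^2$.

Let $P^\rho$ be the projection onto $\rho K_b$. Thus $P^\rho\tilde y$ is the fit of the LASSO with $\ell_1$ budget $\rho$ (Tibshirani 1996). This fit controls the variation of $p$.

**Lemma 4 (Domination).** *For $\rho\ge\tau^{-2}$ and every pair in $\Omega_b$,*
$$|\Delta p|\lesssim W\big(|\Delta P^\rho\tilde y|+\rho^{-1/2}\big).$$
*In particular, $p$ is $CW$-Lipschitz on $\Omega_b$.*

It is tempting to use the fit as the code and the LASSO residual as the residual. This fails. If the fit moves by $\eta h$ when the point moves by $h$, then the residual loses about $2\eta|h|^2$ of squared length, while the code records only $\eta^2|h|^2$. Over many stages a distance can vanish unrecorded.

The remedy is that the loss at one budget is recorded by the fit at a much larger budget. Averaging along the path with geometric weights then makes the two quantities comparable. This gives part (a) below, which has an additive tolerance $\zeta$. Part (b) has no tolerance, but it applies only at smaller distances.

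**Proposition 1 (Splitting).** *Let $\varepsilon,\tau\in(0,1/6]$ and $\kappa=\varepsilon\tau/W$. Consider either of the following regimes.*

- *(a) $\zeta\in(0,\tau]$ is arbitrary, $s=\varepsilon\tau$, and $N_0=\zeta^{-O(\log(1/\varepsilon))}\log n$.*
- *(b) $\zeta=0$, $s$ is a suitable number in $[(\kappa/\log n)^C,\varepsilon\tau]$, and $N_0=(\kappa^{-1}\log n)^{O(1)}$.*

*Here $s$ and $N_0$ do not depend on the stream. For every $b$ there are maps $q_b$, $E_b$, $R_b$ from $\Omega_b$ into $\mathbb R^n$, $\mathbb R^{N_0}$ and a Hilbert space, respectively, determined by $y_1,\dots,y_b$, with the following properties. The map $q_b$ is $CW$-Lipschitz and $|q_b-p|\le\kappa$. For every pair with $d\le s$, writing $\mathcal E=\varepsilon d^2+\zeta^2$,*

$$c\big(|\Delta E_b|^2+W^{-2}|\Delta q_b|^2\big)-C\mathcal E\ \le\ d^2-|\Delta R_b|^2\ \le\ C|\Delta E_b|^2+C\mathcal E.\tag{4}$$

### 3.4 The Cascade Algorithm

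Let $B$ be an $(L,D,N)$-embedder. Put $\tau=2^{-L}/6$ and $r=\kappa s/4$. Algorithm 1 joins the splittings of different times using the late labels.

> **Algorithm 1: One stage**
>
> **Input:** a stream in the unit ball. On the arrival of $y=y_t$:
>
> 1. Compute $\hat p(y)=\sum_b\xi_b^+(y)^2\,q_b(y)$ and feed it to $B$. Call the output $Z'(y)$.
> 2. Compute $Z''(y)=\sum_b\xi_b^+(y)\,e_b\otimes\chi_r(E_b(y))$.
>
> **Output:** the code $Z=(Z',Z'')$ and the residual $y^+=\big(\xi_b^+(y)\,\varphi_r(R_b(y))\big)_b$.

The code has dimension $N+O(W^2N_0^2\log n)$.

**Proposition 2 (One stage).** *Assume $\zeta\le\varepsilon r$, and write $d^+=|\Delta y^+|$.*

- *(S1) For every pair, $|\Delta Z|^2\le C(DW)^2\big(d^2-(d^+)^2+C\mathcal E\big)$.*
- *(S2) If $d\le\varepsilon r$, then $d^2-(d^+)^2\le C|\Delta Z|^2+C\mathcal E$.*
- *(S3) If $2^{1-L}\le d\le1/2$, then $|\Delta Z|\ge d/2$.*

Let $J$ be a positive integer with $2^{-JL}\le\varepsilon r$. Algorithm 2 runs $2J$ cascades of $m$ stages. Each stage has its own copy of $B$.

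> **Algorithm 2: Widening**
>
> On the arrival of $x$, for each $i=0,\dots,2J-1$:
>
> 1. Set $x^{(1)}=x$ and $\varrho_j=2^{3-iL/2-JL(j-1)}$ for $j=1,\dots,m$.
> 2. For $j=1,\dots,m$, feed $y=\varphi_{\varrho_j}(x^{(j)})/\varrho_j$ to stage $(i,j)$. Record $\varrho_jZ(y)$, and set $x^{(j+1)}=\varrho_j\,y^+$.
>
> **Output:** the concatenation of the recorded codes, repaired by Lemma 2 and rescaled.

## 4 Distortion and Dimension

The first theorem shows that Algorithm 2 widens the range by a factor $m$ while multiplying the distortion only by $CW$.

**Theorem 1 (Widening).** *There is an absolute constant $C_0$ with the following property. Let $m\ge2$ be an integer and $L\ge\log(C_0Wm)$. Suppose that an $(L,D,N)$-embedder exists with $D\le4^L$. Then there is an $(mL,\ CWD,\ Cm(N+N_1))$-embedder, where*

- *(a) $N_1=2^{O(mL\log m)}\log^3n$ in general;*
- *(b) $N_1=2^{O(L)}$ if, in addition, $L\ge\log\log n$.*

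We start from Lemma 3 and apply part (a) repeatedly until $L$ has order $\log\log n\Phi$. One application of part (b) then covers all scales.

**Theorem 2 (Online dimension reduction).** *For all $n\ge4$ and $\Phi\ge1$ there is a deterministic online map $F$ into $\mathbb R^N$, where*
$$N=(\log n\Phi)^{O(1)},\qquad D=2^{O(\log^*n\,\cdot\,\log^*(n\Phi))},$$
*such that on every stream of $n$ points of a Hilbert space,*
$$|x_t-x_u|\le|F(x_t)-F(x_u)|\le D\,|x_t-x_u|\qquad\text{whenever }1\le|x_t-x_u|\le\Phi.$$
*The upper bound holds for all pairs.*

**Remark 1.** We add three comments on Theorem 2.

- For $\Phi\le2^{(\log n)^{O(1)}}$, the dimension is $(\log n)^{O(1)}$ and the distortion is $2^{O((\log^*n)^2)}$. Neither depends on the ambient dimension.
- In this range the dimension is optimal up to the exponent. Even offline, embedding $n$ equidistant points with distortion $D$ requires $(2D+1)^N\ge n$, by a volume count.
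- By (F2), the outputs extend to a $D$-Lipschitz map on the whole space. Hence no deterministic procedure that makes $n$ queries to an unknown $D$-Lipschitz map into $\mathbb R^N$ can be sure that two of its queries, at distance in $[1,\Phi]$, are contracted. This holds however large the dimension of the domain is.

## 5 Conclusions

We have shown that adaptively chosen Euclidean points can be embedded irrevocably into polylogarithmic dimension with almost constant distortion. Stable labels allow the linear map to be renewed at every step. The splitting into codes and residuals keeps the losses at different scales from adding up. It remains open whether polylogarithmic dimension allows distortion $1+\varepsilon$, whether the dependence on $\Phi$ can be removed, and whether the same bounds can be attained in polynomial time.

## References

Alon N, Babai L, Itai A (1986) A fast and simple randomized parallel algorithm for the maximal independent set problem. J Algorithms 7

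Assouad P (1983) Plongements lipschitziens dans $\mathbb R^n$. Bull Soc Math France 111

Bartal Y, Recht B, Schulman LJ (2011) Dimensionality reduction: beyond the Johnson–Lindenstrauss bound. SODA

Beimel A, Nissim K, Stemmer U (2013) Private learning and sanitization: pure vs. approximate differential privacy. APPROX-RANDOM

Ben-Eliezer O, Jayaram R, Woodruff DP, Yogev E (2020) A framework for adversarially robust streaming algorithms. PODS

Bhore S, Filtser A, Tóth CD (2024) Online duet between metric embeddings and minimum-weight perfect matchings. SODA; arXiv:2310.14078

Bogdanov A, Rosen A, Vafa N, Vaikuntanathan V (2025) Adaptive robustness of hypergrid Johnson–Lindenstrauss. arXiv:2504.09331

Bun M, Nissim K, Stemmer U, Vadhan S (2015) Differentially private release and learning of threshold functions. FOCS

Cherapanamjeri Y, Nelson J (2020) On adaptive distance estimation. NeurIPS

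Elkin M, Filtser A, Neiman O (2017) Terminal embeddings. Theor Comput Sci 697

Engebretsen L, Indyk P, O'Donnell R (2002) Derandomized dimensionality reduction with applications. SODA

Gottlieb LA, Krauthgamer R (2015) A nonlinear approach to dimension reduction. Discrete Comput Geom 54

Guo C, Jiang SHC, Krauthgamer R, Woodruff DP, Xie S, Zhou S (2026) Adversarially robust streaming algorithms for $(k,z)$-clustering. arXiv:2611.07678

Hardt M, Woodruff DP (2013) How robust are linear sketches to adaptive inputs? STOC

Impagliazzo R, Lei R, Pitassi T, Sorrell J (2022) Reproducibility in learning. STOC

Indyk P, Magen A, Sidiropoulos A, Zouzias A (2010) Online embeddings. APPROX-RANDOM

Johnson WB, Lindenstrauss J (1984) Extensions of Lipschitz mappings into a Hilbert space. Contemp Math 26

Kirszbraun MD (1934) Über die zusammenziehende und Lipschitzsche Transformationen. Fund Math 22

Mahabadi S, Makarychev K, Makarychev Y, Razenshteyn I (2018) Nonlinear dimension reduction via outer bi-Lipschitz extensions. STOC

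Narayanan S, Nelson J (2019) Optimal terminal dimensionality reduction in Euclidean space. STOC

Nash J (1954) $C^1$ isometric imbeddings. Ann Math 60

Newman I, Rabinovich Y (2020) Online embedding of metrics. SWAT; expanded version arXiv:2303.15945

Schoenberg IJ (1938) Metric spaces and positive definite functions. Trans Amer Math Soc 44

Tibshirani R (1996) Regression shrinkage and selection via the lasso. J R Stat Soc B 58

## Supplementary Material: Proofs

### Proof of Lemma 1

For each $T$ we construct sets $A_T(f)$ of at most $k_T$ active indices, for $f\in\mathcal M_T$, and a number $\delta_T\le1/3$, with the following property.

$(*)$ For every $f$, some index belongs to $A_T(g)$ for all $g\in\mathcal M_T$ with $\|g-f\|_\infty\le\delta_T$.

Define the depth of $a\in[T]$ as $\min(f(a),1-f(a-1))$. It is 1-Lipschitz in $f$, and it is positive exactly when $a$ is active. Its superlevel sets are intervals. The first $a$ with $f(a)\ge1/2$ has depth at least $1/2$. For $T\le2$ we may therefore take all active indices and $\delta_T=1/3$.

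For $T\ge3$ let $h=\lfloor\log T\rfloor+1<T$. For $0\le j\le h$, let $\mu(j)$ be the largest depth of a multiple of $2^j$ in $[T]$, or 0 if there is none. Then $f'(j)=\mathrm{clip}(2-6\mu(j))$ defines $f'\in\mathcal M_h$, and the map $f\mapsto f'$ is 6-Lipschitz.

Suppose that $j$ is active for $f'$, so that $\mu(j)<1/3$ and $\mu(j-1)>1/6$. The nonempty interval $I_f$ of indices of depth at least $1/3$ contains no multiple of $2^j$. Thus $I_f\subset(i2^j,(i+1)2^j)$ for a unique integer $i$. The interval of indices of depth above $1/6$ contains $I_f$ and a multiple of $2^{j-1}$. It therefore contains one of the three candidates
$$i2^j,\qquad i2^j+2^{j-1},\qquad(i+1)2^j.$$
Let $A_T(f)$ consist of the active candidates obtained from all $j\in A_h(f')$. Put $k_T=3k_h$ and $\delta_T=\delta_h/6$.

To verify $(*)$, take the index $j$ that $(*)$ provides for $f'$, and a candidate $a$ of depth above $1/6$. Let $\|g-f\|_\infty\le\delta_T$. Then $j\in A_h(g')$. Both $I_f$ and $I_g$ contain an index whose depth for $f$ is at least $1/2$, so they determine the same $i$. Finally, $a$ is still active for $g$. Hence $a\in A_T(g)$.

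The recursion has depth $O(\log^*n)$, so $k_n$ and $1/\delta_n$ are $2^{O(\log^*n)}$. Define
$$w_a(f)=\min\big(\delta_n,\ \inf\{\|f-g\|_\infty:\ g\in\mathcal M_n,\ a\notin A_n(g)\}\big).$$
Each $w_a$ is 1-Lipschitz and vanishes unless $a\in A_n(f)$. By $(*)$, $|w(f)|\ge\delta_n$. So $\xi=w/|w|$ has at most $k_n$ nonzero entries and is $2\sqrt{2k_n}/\delta_n$-Lipschitz. ∎

### Proof of Lemma 2

Let $\lambda_t=3-1/(6t)$. This sequence is strictly increasing and $\lambda_t^2\ge8$. We keep the first $t$ outputs $\lambda_t$-Lipschitz. If $x_t$ repeats an earlier point, copy the earlier output. Otherwise let $v'_t$ be the point nearest to $v_t$ in the intersection of the balls with centers $v'_i$ and radii $\lambda_t|x_i-x_t|$, for $i<t$. By (F2) with constant $\lambda_{t-1}$, some point satisfies all these constraints strictly.

We prove by induction on $t$ that for every $u\in[n]$, past or future,

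$$|v'_t-v_u|^2\le4|x_t-x_u|^2+2\gamma^2.\tag{5}$$

Taking $u=t$ then gives the lemma. For a repeated point, (5) is inherited.

For a new point, the Karush–Kuhn–Tucker conditions give a convex combination $v'_t=w_0v_t+\sum_{i<t}w_iv'_i$, in which $w_i>0$ only if $|v'_i-v'_t|=\lambda_t|x_i-x_t|$. For two such indices, the Lipschitz bound on earlier outputs gives
$$\langle v'_i-v'_t,\ v'_j-v'_t\rangle\ge\lambda_t^2\langle x_i-x_t,\ x_j-x_t\rangle.$$
Put $e=v'_t-v_t$ and $\bar x=\sum_{i<t}w_i(x_i-x_t)$. Since $\sum_{i<t}w_i(v'_i-v'_t)=w_0e$, we obtain $\lambda_t|\bar x|\le w_0|e|$.

Write $d=|x_t-x_u|$. The variance identity and the induction hypothesis give
$$\begin{aligned}|v'_t-v_u|^2&=w_0\big(|v_t-v_u|^2-|e|^2\big)+\sum_{i<t}w_i\big(|v'_i-v_u|^2-\lambda_t^2|x_i-x_t|^2\big)\\&\le w_0(2d^2-|e|^2)+2\gamma^2+4\sum_{i<t}w_i\big(|x_i-x_u|^2-|x_i-x_t|^2\big)\\&\le w_0(2d^2-|e|^2)+2\gamma^2+4(1-w_0)d^2+8|\bar x|d.\end{aligned}$$
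Finally $8|\bar x|d\le\sqrt8\,w_0|e|d\le w_0(|e|^2+2d^2)$, which proves (5). ∎

### Proof of Lemma 3

Put $y_t=\varphi_1(x_t)$ and $\tau=2^{-L}/112$. At time $a$, choose $G_a$ by (F1) for $y_1,\dots,y_a$ with $\eta=\tau^2$. For a stream point $y$ define
$$v(y)=\sum_a\xi_a(y)\,e_a\otimes G_a\Pi_ay.$$

Consider a pair with $d=|\Delta x|$, and let $u_a=\Delta(\xi_a\Pi_ay)$ and $A=|\Delta(\xi\otimes y)|$. By (F1),
$$\Big|\sum_a|G_au_a|^2-\sum_a|u_a|^2\Big|\le\tau^2\sum_a\big(\xi_a(y)+\xi_a(y')\big)^2\le4\tau^2.$$
Since $|y-\Pi_ay|\le2\tau$ for early labels, $(\sum_a|u_a|^2)^{1/2}$ is within $4\tau$ of $A$. Thus $(\sum_a|G_au_a|^2)^{1/2}$ is within $6\tau$ of $A$.

By (3), $A\le7Wd/\tau$. Because $\langle y,y'\rangle\ge0$ and $\langle\xi(y),\xi(y')\rangle\le1$, we also have $A\ge|\Delta y|$, which is at least $d/\sqrt2$ when $d\le1$. So (2) gives
$$|\Delta v|\le9Wd/\tau+8\tau\ \text{ for all pairs},\qquad|\Delta v|\ge d/2-5\tau\ \text{ for }d\le1.$$
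Apply Lemma 2 to the points $9Wx_t/\tau$ with $\gamma=8\tau$. The output is $27W/\tau$-Lipschitz in $x$. For $2^{-L}\le d\le1$ it satisfies $|\Delta v'|\ge d/2-28\tau\ge d/4$. Hence $4v'$ is the required embedder. ∎

### Proof of Lemma 4

For $|z|\le1$ and $v\in K_b$, (F3) and the symmetry of $K_b$ give

$$|\langle z-P^\rho z,v\rangle|\le\rho^{-1}\langle z-P^\rho z,P^\rho z\rangle\le\frac1{4\rho}.\tag{6}$$

Put $\beta=|\Delta P^\rho\tilde y|+\rho^{-1/2}$. By (6), every $v\in2K_b$ satisfies
$$\langle\Delta\tilde y,v\rangle\le|\Delta P^\rho\tilde y|\,|v|+1/\rho.$$
We apply this twice, with $a\le b$.

First take $v=(\Delta\Pi_a,0)$. By (F3), $|\Delta\Pi_a|^2\le\sqrt2\langle\Delta\tilde y,v\rangle$, and so $|\Delta\Pi_a|\lesssim\beta$. In particular $d\le|\Delta\Pi_b|+4\tau\lesssim\beta+\tau$.

Next take $v=\pm(0,\psi(y_u))$ for $u\le a$. This gives $|\Delta c_a|\le2\beta/\tau$. The two functions that define the early labels both equal 1 from time $b$ on. Hence $|\Delta\xi|\le8W\beta/\tau$, and $\sum_a|\Delta(\xi_a^2)|\lesssim\min(1,W\beta/\tau)$.

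Now write
$$p(y)-p(y')=\sum_a\xi_a(y)^2\,\Delta\Pi_a+\sum_a\Delta(\xi_a^2)\,(\Pi_ay'-y').$$
If $a$ is an early label of either point, then $|\Pi_ay'-y'|\le2\tau+d\lesssim\beta+\tau$. Both sums are therefore $O(W\beta)$. Since $\beta\le d+\rho^{-1/2}$, letting $\rho\to\infty$ gives the Lipschitz bound. ∎

### Proof of Proposition 1

We drop the index $b$ from $K,q,E,R$ and write $h=\Delta\tilde y$. For $d\le\varepsilon\tau$ we have $(1-\varepsilon)d^2\le|h|^2\le d^2$.

**Part (a).** Let $\rho=\zeta^{-2}$ and $k_0=\lceil\log(1/\varepsilon)\rceil$. For $1\le k\le k_0$, let $P_k$ be the projection onto $\rho^kK$. Choose $G$ by (F1) for the generators of $K$, with $\eta=\zeta^2\rho^{-2k_0}/4$. Set
$$q=p,\qquad E(y)=\big(2^{-k/2}GP_k\tilde y\big)_k,\qquad R(y)=\big(2^{-k/2}(\tilde y-P_k\tilde y)\big)_k.$$
The dimension of $E$ is as stated.

Put $h_k=\Delta P_k\tilde y\in2\rho^kK$ and $S=\sum_k2^{-k}|h_k|^2$. By (F1), $\big||\Delta E|^2-S\big|\le\zeta^2$. By Lemma 4, $W^{-2}|\Delta q|^2\lesssim|h_1|^2+\zeta^2\lesssim S+\zeta^2$.

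The key step is the interlacing inequality

$$|h_k|^2\le\langle h,h_k\rangle\le|h_{k+1}|^2+2\zeta^2.\tag{7}$$

The left side is (F3), and holds for all $k\le k_0$. For the right side, with $k<k_0$, apply (6) with budget $\rho^{k+1}$ to both points. This gives $\langle h-h_{k+1},h_k\rangle\le1/\rho=\zeta^2$. Hence
$$\langle h,h_k\rangle\le\tfrac12|h_{k+1}|^2+\tfrac12|h_k|^2+\zeta^2\le\tfrac12|h_{k+1}|^2+\tfrac12\langle h,h_k\rangle+\zeta^2,$$
which proves (7).

Expanding $|\Delta R|^2=\sum_k2^{-k}|h-h_k|^2$, we find
$$d^2-|\Delta R|^2=\sum_k2^{-k}\big(2\langle h,h_k\rangle-|h_k|^2\big)+O(\varepsilon d^2).$$
By (7), the sum is at least $S$. By (7) and $\langle h,h_{k_0}\rangle\le d^2$, it is at most $4S+4\zeta^2+2\varepsilon d^2$. This proves (4).

**Part (b).** *Step 1: a smooth approximation of $p$.* Let $V$ be the span of $K$. Let $P=P^\rho$, where $\rho^{-1/2}=c\kappa/W$.

Choose a maximal $\rho^{-1/2}$-separated subset of $\{P\tilde y:y\in\Omega_b\}$. For each of its points choose a preimage $y$, and send the point to $p(y)$. By Lemma 4 this map is $C_1W$-Lipschitz, for an absolute constant $C_1\ge1$. Extend it by (F2) and compose with $\Pi_b$. We obtain a $C_1W$-Lipschitz map $f_0:V\to\mathrm{conv}\{y_1,\dots,y_b\}$. By maximality and Lemma 4, $|f_0(P\tilde y)-p(y)|\le\kappa/2$ on $\Omega_b$ if $c$ is small.

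The map $f=(f_0\circ P)/(C_1W)$ is 1-Lipschitz, and it depends only on the component of its argument in $V$. Let $g$ be a standard Gaussian vector in $V$, and set
$$f_\sigma(z)=\mathbb E f(z+\sigma g),\qquad q(y)=C_1Wf_\sigma(\tilde y).$$
Then $q$ is $C_1W$-Lipschitz. By (F3),
$$\mathbb E|P(z+\sigma g)-Pz|^2\le2\sigma\rho\ \mathbb E\max_{v\in K}\langle g,v\rangle\lesssim\sigma\rho\sqrt{\log n}.$$
So $|q-p|\le\kappa$ for $\sigma=c\kappa^2/(W^2\rho\sqrt{\log n})$. We take $s=\varepsilon^3\sigma$.

*Step 2: the code.* Gaussian integration by parts gives
$$Df_\sigma(z)h=\sigma^{-1}\,\mathbb E\big[f(z+\sigma g)\langle g,h\rangle\big].$$
Since $\mathbb E|\langle g,h\rangle|\le d$, it follows that $\Delta f_\sigma\in(d/\sigma)\,\mathrm{conv}\{\pm y_u:u\le b\}$. Choose $G$ by (F1) for $y_1,\dots,y_b$ with $\eta=\varepsilon\sigma^2$, and put $E(y)=Gf_\sigma(\tilde y)$. Then $|\Delta E|^2=|\Delta f_\sigma|^2+O(\varepsilon d^2)$. To prove (4), it remains to find $R$ such that, for $d\le s$,

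$$|\Delta R|^2=d^2-|\Delta f_\sigma|^2+O(\varepsilon d^2).\tag{8}$$

*Step 3: the residual.* Put $\sigma_1=\sigma\sqrt{1-\varepsilon^2}$ and $\sigma_2=\varepsilon\sigma$. For $w\in V$ define
$$A(w)=\big(I-Df_{\sigma_1}(w)^*Df_{\sigma_1}(w)\big)^{1/2}.$$
Let $\gamma_z$ be the Gaussian density on $V$ with covariance $\sigma_2^2I$, centered at the component of $z$ in $V$. Let $R(y)$ be the square-integrable function
$$w\longmapsto\sqrt{\gamma_{\tilde y}(w)}\ \varphi_{\varepsilon\sigma_2}\big(A(w)\tilde y\big).$$

Write $z=\tilde y$ and $z'=\tilde y'$. We have $\|\sqrt{\gamma_z}-\sqrt{\gamma_{z'}}\|_2\le d/(2\sigma_2)$ and $|\varphi_{\varepsilon\sigma_2}|\le\varepsilon\sigma_2$. So replacing $\gamma_{z'}$ by $\gamma_z$ changes $R(y')$ by at most $\varepsilon d$. Since $d\le\varepsilon^2\sigma_2$, inequality (1) now gives
$$|\Delta R|^2=|h|^2-\mathbb E|u(z+\sigma_2g)|^2+O(\varepsilon d^2),\qquad\text{where }u(w)=Df_{\sigma_1}(w)h.$$

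We need one observation. Suppose that a vector-valued function $U$ on $V$ satisfies $|U|\le d$. Then $w\mapsto\mathbb EU(w+\theta g)$ has partial derivatives $\theta^{-1}\mathbb E[U(w+\theta g)g_i]$. By Bessel's inequality, its derivative has Hilbert–Schmidt norm at most $d/\theta$.

Apply this to $U=Df(\cdot)h$, which exists almost everywhere by Rademacher's theorem. With $\theta=\sigma$ we get
$$|\Delta f_\sigma-Df_\sigma(z)h|\le d^2/\sigma\le\varepsilon d.$$
With $\theta=\sigma_1$, the Gaussian Poincaré inequality shows that $u(z+\sigma_2g)$ has variance at most $\sigma_2^2d^2/\sigma_1^2\le2\varepsilon^2d^2$. Its mean is $Df_\sigma(z)h$. Therefore $\mathbb E|u(z+\sigma_2g)|^2=|\Delta f_\sigma|^2+O(\varepsilon d^2)$, which proves (8). ∎

### Proof of Proposition 2

All late labels of $y_t$ are at most $t$, so the stage is online. Moreover $|\hat p(y)-y|\le2\tau+\kappa\le3\tau$. Hence $|\Delta\hat p|$ is within $6\tau=2^{-L}$ of $d$. If $2^{1-L}\le d\le1/2$, then $2^{-L}\le d/2\le|\Delta\hat p|\le1$, and the guarantee of $B$ gives (S3).

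Suppose that $d\le\tau/6$. Then both points lie in $\Omega_b$ for every late label $b$ of either point. Write $\mathbb E_b$ for the average with weights $\xi_b^+(y)^2$. By (3),

$$\Delta\hat p=\mathbb E_b\Delta q_b+\sum_b\Delta\big((\xi_b^+)^2\big)\big(q_b(y')-p(y')\big)=\mathbb E_b\Delta q_b+O(\varepsilon d).\tag{9}$$

So $|\Delta\hat p|\lesssim Wd$. The same bound holds for $d>\tau/6$, because then $|\Delta\hat p|\le d+6\tau\le37d$.

*Pairs with $d>s$.* Here $d^+\le2r\le d/2$. Also $|\Delta Z'|\lesssim DWd$ and $|\Delta Z''|\lesssim r\le d$. This gives (S1).

*Pairs with $d\le s$.* By (2) and (3), replacing $\xi^+(y')$ by $\xi^+(y)$ changes both $Z''(y')$ and the residual of $y'$ by $O(Wdr/\tau)=O(\varepsilon d)$. By (4), $|\Delta E_b|$ and $|\Delta R_b|$ are $O(d+\zeta)$. Consequently

$$(d^+)^2=\mathbb E_b|\Delta\varphi_r(R_b)|^2+O(\mathcal E),\tag{10}$$

$$\tfrac12\mathbb E_b|\Delta\chi_r(E_b)|^2-C\mathcal E\le|\Delta Z''|^2\le\tfrac32\mathbb E_b|\Delta\chi_r(E_b)|^2+C\mathcal E.\tag{11}$$

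The maps $\varphi_r$ and $\chi_r$ are 1-Lipschitz. So (10) and the left side of (4) give
$$\mathbb E_b\big(|\Delta E_b|^2+W^{-2}|\Delta q_b|^2\big)\lesssim d^2-(d^+)^2+C\mathcal E.$$
Together with (9), (11) and $|\Delta Z'|\le D|\Delta\hat p|$, this proves (S1).

Finally let $d\le\varepsilon r$. Since $\zeta\le\varepsilon r$, both $|\Delta E_b|$ and $|\Delta R_b|$ are $O(\varepsilon r)$. By (1), deleting $\varphi_r$ and $\chi_r$ from (10) and (11) costs only $O(\mathcal E)$. The right side of (4) then gives (S2). ∎

### Proof of Theorem 1

Take $\varepsilon=c_*/m$ for a small absolute constant $c_*$, and take $C_0\ge\max(2^{14},1/c_*)$. Then $L\ge14$, $\varepsilon/W\ge2^{-L}$ and $\kappa\ge2^{-2L}/6$. For each part of the theorem we use the corresponding regime of Proposition 1. In both cases $\varepsilon r\ge2^{-JL}$ for an absolute positive integer $J$.

In regime (a) set $\zeta=2^{-(J+4)mL}$, which is at most $\varepsilon r$. Algorithm 2 has $2Jm$ stages, and Proposition 1 gives the stated dimensions.

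Fix a pair at distance $d$ and one cascade. Let $\tilde d_j=|\Delta x^{(j)}|$ and $d_j=|\Delta\varphi_{\varrho_j}(x^{(j)})|\le\tilde d_j$. Let $z_j$ be the distance between the codes recorded at stage $j$.

*Upper bound.* Since $\varrho_j\le8$, (S1) gives
$$z_j^2\le C(DW)^2\big(d_j^2-\tilde d_{j+1}^2+C\varepsilon d_j^2+C\zeta^2\big).$$
The left side is nonnegative, so $\tilde d_{j+1}^2\le(1+C\varepsilon)\tilde d_j^2+C\zeta^2$. For small $c_*$ it follows that $\tilde d_j^2\le2d^2+Cm\zeta^2$ for all $j$. Summing over the stages and the cascades, the concatenated code $F_0$ satisfies

$$|\Delta F_0|\le CDW\big(d+\sqrt m\,\zeta\big).\tag{12}$$

*Lower bound.* Let $2^{-mL}\le d\le1$. Then $\zeta^2\le\varepsilon d^2$, so $\tilde d_j\le2d$ for all $j$. Taken over all cascades, the radii $\varrho_j$ are the numbers $2^{3-kL/2}$ with $0\le k<2Jm$. So some cascade has a stage $j$ with
$$2^{4-L}\le2^{-3-L/2}\le d/\varrho_j\le1/8.$$

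In that cascade, (1) gives
$$\sum_{k\le j}(\tilde d_k^2-d_k^2)\le\sum_{k\le j}\frac{8d^4}{\varrho_k^2}\le\frac{d^2}4.$$
For $k<j$ we have $d_k/\varrho_k\le\varrho_j/\varrho_k\le\varepsilon r$. So (S2) applies, and for small $c_*$,
$$\sum_{k<j}(d_k^2-\tilde d_{k+1}^2)\le C\sum_{k<j}z_k^2+Cm\varepsilon d^2\le C\sum_{k<j}z_k^2+\frac{d^2}4.$$
Adding the two estimates and telescoping yields
$$\frac{d^2}2\le d_j^2+C\sum_{k<j}z_k^2.$$
If $d_j<d/2$, then $\sum_{k<j}z_k^2\ge cd^2$. Otherwise $2^{1-L}\le d_j/\varrho_j\le1/2$, and (S3) gives $z_j\ge d/4$. In both cases $|\Delta F_0|\ge cd$.

*Repair.* By (12), Lemma 2 applies to the points $CDWx_t$ with $\gamma=CDW\sqrt m\,\zeta$. Since $D\le4^L$ and $Wm\le2^L/C_0$, we have $\gamma\le(C/C_0)2^{-mL}$. For large $C_0$, the repaired map is $CDW$-Lipschitz and retains half of the lower bound for $2^{-mL}\le d\le1$. Rescaling by an absolute constant completes the proof. ∎

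### Proof of Theorem 2

Enlarge $C_0$ so that it exceeds the constants in the distortion bounds of Lemma 3 and Theorem 1. Put $w=\lceil\log(C_0W)\rceil$. Let $\ell$ be the least power of two with $\ell\ge w+1+\log\log(n\Phi)$. Then $2^\ell=(\log n\Phi)^{O(1)}$.

*The schedule.* Set $L_0=\ell$. While $L_i>16w$, let $m_i$ be the largest power of two not exceeding
$$\min\Big(2^{\ell/L_i},\ \frac{L_i}{w+\log L_i}\Big),$$
and put $L_{i+1}=L_i/m_i$. Then

$$m_i\ge2,\qquad L_{i+1}\ge w+\log m_i,\qquad m_iL_{i+1}\log m_i\le\ell.\tag{13}$$

The process stops at some index $k$ with $w\le L_k\le16w$.

We claim that $k=O(\log^*\ell)$. A step with $m_i=2^{\ell/L_i}$ replaces the ratio $u=\ell/L_i$ by $u2^u$. This ratio never decreases and never exceeds $\ell$, so there are $O(\log^*\ell)$ such steps. Every other step gives $L_{i+1}<2w+2\log L_i$. It therefore either ends the process or gives $L_{i+1}<4\log L_i$. There are $O(\log^*\ell)$ of these steps as well.

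*The construction.* Lemma 3 with $L=L_k$ gives distortion $CW2^{L_k}$. This is $W^{O(1)}$ and at most $4^{L_k}$. The dimension is $2^{O(\ell)}$.

Apply Theorem 1(a) with $(L,m)=(L_{i+1},m_i)$ for $i=k-1,\dots,0$. The condition on $L$ holds by (13). The condition $D\le4^L$ is preserved, because $CWD\le2^L4^L\le4^{mL}$. By (13), each application has $N_1=2^{O(\ell)}$. The factors $Cm_i$ have product at most $C^k\ell=2^{O(\ell)}$. We obtain an $(\ell,W^{O(k+1)},2^{O(\ell)})$-embedder whose distortion is at most $4^\ell$.

Finally apply Theorem 1(b) with $L=\ell$ and $m=\max(2,\lceil\log\Phi\rceil)$. Its hypotheses hold by the choice of $\ell$. The new embedder has range $m\ell\ge\log\Phi$, dimension $2^{O(\ell)}=(\log n\Phi)^{O(1)}$, and distortion
$$W^{O(k+1)}=2^{O(\log^*n\,\cdot\,\log^*(n\Phi))}.$$
Running it on the points $x_t/\Phi$ and multiplying the outputs by $\Phi$ gives the theorem. ∎
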